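\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^3}
\newcommand{\SSS}{S^3\times S^3}
\newcommand{\ph}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
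\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\title{The boundary of the $\G$ moduli space at a conifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the Gromov--Hausdorff closure of the moduli space of compact $\G$~manifolds near a \emph{conically singular} $\G$~manifold $X$ whose cones have as links the homogeneous nearly K\"ahler $\CP$ or $\SSS$. Periods identify a neighbourhood of $X$ with a neighbourhood of the vertex in an explicit union of polyhedral cones, modulo a finite group. In particular, every $\G$~manifold close to $X$ is a Bryant--Salamon desingularization of $X$ and is determined by its periods. The proof rests on a local regularity theorem: a ball in any $\G$~manifold that is Gromov--Hausdorff close to one of these two cones is close to a Bryant--Salamon manifold at every scale.

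As applications, we give a necessary and sufficient condition for $X$ to be a limit of smooth $\G$~manifolds, show that cones over $\CP$ can always be smoothed, and show that each such degeneration shrinks a calibrated sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we study how smooth $\G$~manifolds degenerate to \emph{conically singular} (CS) ones. A CS $\G$~manifold is a compact space $X$ with finitely many singular points, at each of which a torsion-free $\G$~structure converges at a polynomial rate to a cone. Karigiannis~\cite{K} showed that, under a cohomological condition, $X$ can be desingularized by gluing in \emph{asymptotically conical} (AC) $\G$~manifolds such as those of Bryant--Salamon~\cite{BS}. Karigiannis--Lotay~\cite{KL} developed the deformation theory of both kinds of space. They proved that $X$ is unobstructed when its links are the homogeneous $\CP$ or $\SSS$, and that for one singular point the desingularization has exactly one more modulus than $X$. They took this count as evidence that CS manifolds make up a boundary of the moduli space of smooth $\G$~manifolds~\cite[\S6.5]{KL}.

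To turn the count into a theorem one needs three things that gluing does not provide. A $\G$~manifold close to $X$ must contain Bryant--Salamon bubbles and no others. It must be the manifold that gluing produces. Finally, the smooth and singular spaces must fit together continuously. We prove all three, assuming only closeness in the Gromov--Hausdorff distance.

Ozuch~\cite{Oz} proved that Einstein $4$-manifolds near an orbifold come from gluing, and limits of polarized K\"ahler--Einstein manifolds are understood through the work of Donaldson--Sun~\cite{DS}. The nearest analogue of our local theorem is that of Edelen--Spolaor~\cite{ES} for minimal hypersurfaces near quadratic cones. These results use, respectively, orbifold compactness, algebraic geometry, and barriers. None of these tools is available for $\G$~manifolds, where a bubble could a priori have a singular set of dimension three.

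\subsubsection*{Main results and applications}

Throughout, $\Sigma$ is the homogeneous nearly K\"ahler $\CP$ or $\SSS$, and $C$ is the $\G$~cone over it. A Bryant--Salamon manifold asymptotic to $C$ is determined by its \emph{period} $v=([\ph],[\psi])|_\Sigma\in H^3(\Sigma)\oplus H^4(\Sigma)$. We call it $N_v$, and put $N_0=C$. The set $\cB(\Sigma)$ of these periods is a ray in a line for $\CP$, and three rays in a plane for $\SSS$.

Let $\cM$ be the set of isometry classes of compact $7$-manifolds with holonomy $\G$, of all diffeomorphism types, and let $\overline\cM$ be its closure in the space of compact metric spaces. Let $X$ be a CS $\G$~manifold with smooth part $X^\circ$ and links $\Sigma_1,\dots,\Sigma_n$. An element $p$ of
\[
\cW=H^3(X^\circ)\oplus\im\Big(H^4(X^\circ)\to\bigoplus_i H^4(\Sigma_i)\Big)
\]
restricts to a class $v_i(p)$ on each link. Let $\cP^\circ$ be the set of $p$ for which every $v_i(p)$ is a nonzero element of $\cB(\Sigma_i)$.

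\medskip
\noindent{\bf Main Theorem} (Theorem~\ref{mainthm})
\emph{Suppose that each link of $X$ is $\CP$ or $\SSS$. Then $X\in\overline\cM$ if and only if $\cP^\circ$ is nonempty. In that case a neighbourhood of $X$ in $\overline\cM$ is homeomorphic to a neighbourhood of $0$ in $\overline{\cP^\circ}/\mathrm{Isom}(X)$, where $\mathrm{Isom}(X)$ acts through a finite group.
\begin{itemize}
\item The space corresponding to $p$ is obtained by replacing the $i^{\text{th}}$ cone with $N_{v_i(p)}$.
\item It is smooth, with periods $p$, if $p\in\cP^\circ$. Otherwise it is CS, and retains exactly the cones with $v_i(p)=0$.
\end{itemize}}

The Main Theorem depends on two local results. Limit spaces and scale-invariant norms are defined in Sections~\ref{limitsec} and~\ref{weightsec}.

\medskip
\noindent{\bf Theorem A} (Theorem~\ref{bubblethm})
\emph{A complete noncollapsed limit of $\G$~manifolds, with arbitrary singularities, that has $C$ as a tangent cone at infinity is either $C$ or a Bryant--Salamon manifold.}

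\medskip
\noindent{\bf Theorem B} (Theorem~\ref{canonthm})
\emph{If a ball in a $\G$~manifold is Gromov--Hausdorff close to a ball about the vertex of $C$, then a smaller ball is close to a domain in a Bryant--Salamon manifold, in a scale-invariant $C^k$ norm.}

\subsubsection*{Applications and corollaries}

The following are proved in Section~\ref{appsec}.
\begin{itemize}
\item The space $X$ is a limit of smooth $\G$~manifolds exactly when some class in $H^3(X^\circ)$ restricts to a nonzero Bryant--Salamon period on every link $\SSS$. If all links are $\CP$, then $X$ is \emph{always} such a limit.
\item If $X$ is such a limit and has one singular point, then $\overline\cM$ is locally a half-space modulo a finite group, and its boundary consists of CS manifolds. This is the picture suggested in~\cite{KL}.
\item Every $\G$~manifold close to $C$ contains a small associative $S^3$ or coassociative $S^4$.
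\end{itemize}

For smooth manifolds, Theorem~A is essentially known, by the results of Cheeger--Tian~\cite{CT} and Colding--Minicozzi~\cite{CM} on tangent cones and the uniqueness theorem of~\cite[\S6.3]{KL}. But Theorem~B needs the singular case. As in~\cite{KL}, we extend the symmetries of the cone to the bubble. There this is done with the moduli space of AC structures, which is not available for singular spaces. We instead construct harmonic vector fields on the approximating manifolds and show by an integral identity that their limits preserve $\ph$.

For the Main Theorem, the difficulty is that Theorem~B gives no rate of closeness, while the usual gauge-fixing condition cannot be imposed near a conical point without a finite-dimensional error~\cite[\S5.2]{KL}. We avoid fixing a gauge. We prove an existence theorem that applies to every closed $\G$~structure near the glued one in the scale-invariant norm, and we deduce uniqueness by applying it along a line segment.

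\begin{rmk}
We do not construct compact CS $\G$~manifolds, and we know of no published example; see~\cite{FHN2}. Theorems~A and~B do not depend on their existence. They apply, for instance, to the degenerating noncompact families of Foscolo--Haskins--Nordstr\"om~\cite{FHN1,FHN2}. We also do not treat the cone over $\mathrm{SU}(3)/T^2$, for the reason given in Section~\ref{opensec}.
\end{rmk}

\subsubsection*{Organization of the paper}

Section~\ref{prelimsec} reviews $\G$~structures and their limits. Section~\ref{conesec} concerns the two cones, their invariant deformations, and weighted spaces. Section~\ref{analsec} proves Theorems~A and~B. Section~\ref{modulisec} proves the Main Theorem in five steps. Section~\ref{appsec} contains applications and open problems.

\subsubsection*{Conventions}

Our signs are those of~\cite{KL}. The Laplacian is $\Delta=dd^*+d^*d$, cohomology has real coefficients, and vector fields are identified with $1$-forms. An estimate $T=O(r^\lambda)$ on a conical end includes $\nabla^jT=O(r^{\lambda-j})$. We write $a\lesssim b$ if $a\le cb$ for a constant $c$ independent of the parameters being varied. An unmarked norm $\|\cdot\|$ of a form is the $L^2$ norm.

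\section{Preliminaries on $\G$ manifolds}\label{prelimsec}

\subsection{$\G$ structures}

We recall some facts from~\cite[\S2]{KL}. A $\G$~structure $\ph$ determines a metric and a $4$-form $\psi=\Theta(\ph)=*\ph$. It is \emph{torsion-free} if $\ph$ and $\psi$ are closed, and then we speak of a \emph{$\G$~manifold}. There are splittings $\Omega^2=\Omega^2_7\oplus\Omega^2_{14}$ and $\Omega^3=\Omega^3_1\oplus\Omega^3_7\oplus\Omega^3_{27}$, and
\begin{equation}\label{twoformeq}
*(\ph\wedge\beta)=-2\pi_7\beta+\pi_{14}\beta\qquad\text{for }\beta\in\Omega^2.
\end{equation}
The linearization of $\Theta$ is $L=*(\frac43\pi_1+\pi_7-\pi_{27})$, so $\eta\wedge L\xi$ is symmetric in $\eta$ and $\xi$. We have
\begin{equation}\label{bianchieq}
d\ph=0\quad\Longrightarrow\quad *d\Theta(\ph)\in\Omega^2_{14}.
\end{equation}

Suppose $\ph$ is torsion-free. Then the metric is Ricci-flat, $\Delta$ preserves the splittings, and $\Delta=\nabla^*\nabla$ on $1$-forms. With $\curl Z=*(dZ\wedge\psi)$, the Dirac operator $D(f,Z)=(d^*Z,\,df+\curl Z)$ satisfies $D^2=\Delta$. For any vector field $Z$,
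\begin{equation}\label{lieeq}
\pi_1\Lie_Z\ph=-\tfrac37(d^*Z)\ph,\qquad \pi_7\Lie_Z\ph=\tfrac12*(\curl Z\wedge\ph),\qquad L(\Lie_Z\ph)=\Lie_Z\psi .
\end{equation}

\begin{lemma}\label{idlemma}
Let $\ph$ be torsion-free.
\begin{enumerate}[(a)]
\item If $\Delta u=-14$ and $V=\frac12\nabla u$, then $\eta=\Lie_V\ph-3\ph$ is closed, coclosed and of type $27$.
\item If $\alpha\in\Omega^2_{14}$, then $\pi_{14}(*dLd\alpha)=\Delta\alpha+c_0\,\pi_{14}dd^*\alpha$ for a universal constant $c_0$. If also $d^*\alpha=0$, then $d\alpha$ is of type $27$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $d^*V=-7$ and $\curl V=0$, so $\eta$ is of type $27$ by~\eqref{lieeq}. Both $\eta$ and $-*\eta=L\eta=\Lie_V\psi-4\psi$ are closed.

(b) Differentiating $\alpha\wedge\psi=0$ and $\alpha\wedge\ph=*\alpha$ gives $\pi_1d\alpha=0$ and $\pi_7d\alpha=*(Z\wedge\ph)$, with $Z$ a constant multiple of $d^*\alpha$. Hence $*dLd\alpha=d^*d\alpha-2d^*\pi_7d\alpha=d^*d\alpha+2*(dZ\wedge\ph)$. Now apply $\pi_{14}$ and~\eqref{twoformeq}.
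\end{proof}

\subsection{Limits of $\G$ manifolds}\label{limitsec}

\begin{defn}
A \emph{$\G$~limit space} $Y$ is a noncollapsed pointed Gromov--Hausdorff limit of relatively compact balls $B(q_j,R_j)$ in $\G$~manifolds. It is \emph{complete} if $R_j\to\infty$.
\end{defn}

All balls below are assumed relatively compact. Let $\cV(q,r)$ be the volume of $B(q,r)$ divided by that of a Euclidean ball of radius $r$. We use the following results of Anderson, Colding, Cheeger--Colding and Cheeger--Naber~\cite{An,Co,CC0,CC,CN}.

\begin{enumerate}[(L1)]
\item Limit spaces with a uniform lower volume bound subconverge to a limit space, and volumes converge. A sequence with a $7$-dimensional limit is noncollapsed. The ratio $\cV(q,r)$ is nonincreasing in $r$. If $\cV(q,r)=\cV(q,2r)$, then $B(q,r)$ is a ball about the vertex of a metric cone.
\item There is a decomposition $Y=Y_\reg\sqcup S$, with $Y_\reg$ an open smooth $\G$~manifold. There is $\e_0>0$ such that $\cV(q,r)\ge1-\e_0$ implies $B(q,\e_0r)\subset Y_\reg$. On compact subsets of the regular part of a limit, the $\G$~structures subconverge smoothly after pulling back by embeddings.
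\item If $Y$ is complete, then $Y_\reg$ is connected and $Y$ is its metric completion. In each bounded set, the $\delta$-neighbourhood of $S$ has volume $\lesssim\delta^3$.
\end{enumerate}

\section{$\G$ conifolds}\label{conesec}

\subsection{The two $\G$ cones}

Write $\Sigma=G/H$, where $\CP=\mathrm{Sp}(2)/\mathrm{Sp}(1)\mathrm U(1)$ and $\SSS=\mathrm{SU}(2)^3/\mathrm{SU}(2)$. The group $G$ is simply connected and $H$ is connected. The nearly K\"ahler structure satisfies $d\omega=-3\real\Omega$ and $d\imag\Omega=2\omega^2$, and
\[
\ph_C=r^3\real\Omega-r^2dr\wedge\omega,\qquad \psi_C=-r^3dr\wedge\imag\Omega-\tfrac12r^4\omega^2 .
\]
The vertex is denoted by $o$. The cone has holonomy $\G$, so the only torsion-free $\G$~structures inducing its metric are $\pm\ph_C$. They are exchanged by an isometry, namely the antipodal map of the twistor fibres or the transposition of two factors of $G$.

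On $\CP$ we have $\omega=\omega_1+\omega_2$, with $\omega_1$ vertical and $\omega_2$ horizontal over $S^4$. Here $d\omega_1=-\real\Omega$ and $d\omega_2=-2\real\Omega$. The form $\zeta=2\omega_1-\omega_2$ spans the harmonic $2$-forms. On $\SSS$ we put $\zeta=0$.

A $k$-form on $C$ is \emph{homogeneous of order $\lambda$} if it equals $r^\lambda(r^{k-1}dr\wedge a+r^kb)$ for forms $a,b$ on $\Sigma$.

\begin{prop}\label{specprop}
The following hold for both links.
\begin{enumerate}[(a)]
\item The Laplacian of $\Sigma$ has no eigenvalue in $(0,12]$ on coclosed primitive $(1,1)$-forms, and none below $10$ on coclosed $1$-forms.
\item The metric of $\Sigma$ is isolated among Einstein metrics, up to scale and diffeomorphism.
\item There are no nonconstant homogeneous harmonic functions on $C$ of order in $(-5,1]$ or of order $2$.
\item A closed and coclosed homogeneous $3$-form of order $\lambda\in[-4,0]$ is
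\begin{itemize}
\item a multiple of $\ph_C$, if $\lambda=0$;
\item $\Lie_{\nabla h}\ph_C$ with $h$ harmonic and homogeneous of order $\lambda+2$, if $-3<\lambda<0$;
\item a harmonic $3$-form on $\Sigma$, if $\lambda=-3$;
\item zero, if $-4<\lambda<-3$;
\item a multiple of $r^{-2}dr\wedge\zeta$, if $\lambda=-4$.
\end{itemize}
There are no closed and coclosed homogeneous $2$-forms of order in $(-5,-2)$. Closed and coclosed forms have no logarithmic terms.
\end{enumerate}
\end{prop}
\begin{proof}
These are known results. For (a) see~\cite[\S3.1, \S6.1]{KL} and~\cite{MS,Sc}. For (b), there are no infinitesimal Einstein deformations~\cite{MS2,Sc}, so~\cite[Corollary~12.66]{Be} applies. The first part of (c) is in~\cite[\S3.1]{KL}. Order $2$ corresponds to the eigenvalue $14$ on $\Sigma$. By~\cite{MS}, the eigenvalues on $\CP$ are among the numbers $2(a(a+3)+b(b+1))=0,8,12,20,\dots$ for integers $a\ge b\ge0$, and those on $\SSS$ lie in $\frac32\mathbb Z$. Part (d) is~\cite[\S3.1 and Proposition~6.1]{KL}, combined with (a) and (c).
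\end{proof}

\begin{lemma}\label{twoformlemma}
Let $\sigma$ be a complex $2$-form of type $14$ on $C$, homogeneous of order $\lambda\in\mathbb C$ with $-6\le\real\lambda<-3$. If $\Delta\sigma=0$ and $d^*\sigma=0$, then $\sigma=0$.
\end{lemma}
\begin{proof}
Write $\sigma=r^\lambda(r\,dr\wedge a+r^2b)$. By the formulas for $d^*$ and $\Delta$ on a cone~\cite[\S3.1]{KL}, the equations are
\[
d^*a=0,\quad d^*b=(\lambda+5)a,\quad \Delta a=(\lambda+2)(\lambda+5)a,\quad \Delta b=(\lambda+2)(\lambda+3)b+2da .
\]
In our range $(\lambda+2)(\lambda+5)$ is never a real number $\ge10$, so $a=0$. Then $\sigma$ is tangent to $\Sigma$ and of type $14$, so $b$ is a coclosed primitive $(1,1)$-form. If $(\lambda+2)(\lambda+3)$ is real, it lies in $(0,12]$. So $b=0$ by Proposition~\ref{specprop}(a).
\end{proof}

\subsection{Invariant $\G$ structures and the Bryant--Salamon manifolds}\label{invsec}

The invariant solutions are well known~\cite{BS,Hi,Br,CS}. We need to know how the incomplete ones end, so we include the computation.

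\begin{prop}\label{odeprop}
For $v\in H^3(\Sigma)\oplus H^4(\Sigma)$ there is a $G$-invariant closed $\G$~structure $\ph_v=\ph_C+\xi_v$ on $(r_v,\infty)\times\Sigma$ with the following properties.
\begin{enumerate}[(a)]
\item For $\SSS$, the form $\xi_v$ is the harmonic representative of $v$. For $\CP$, it is $d(f_v(r)\zeta)$ with $f_v=O(|v|r^{-1})$.
\item Let $\ph$ be an invariant torsion-free $\G$~structure on the product of an interval and $\Sigma$. If the $\mathrm{SU}(3)$~structure on one orbit is close to the nearly K\"ahler one after scaling, then $\ph$ is isomorphic to part of some $\ph_v$.
\item The volume of the orbits has positive derivative and tends to $0$ as $r\to r_v$. The inner end is at finite distance.
\item There is a closed set $\cB(\Sigma)$, one ray for $\CP$ and three rays at angles $2\pi/3$ for $\SSS$, such that for $v\in\cB(\Sigma)\setminus\{0\}$ the completion $N_v$ is a Bryant--Salamon manifold with period $v$. For $v\notin\cB(\Sigma)$, the $\delta$-neighbourhood of the inner end has volume comparable to $\delta^{5/3}$ or $\delta^{8/5}$, respectively.
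\end{enumerate}
\end{prop}
\begin{proof}
With $s$ the arclength normal to the orbits, $\ph=\real\Omega_s-ds\wedge\omega_s$ and $\psi=-ds\wedge\imag\Omega_s-\frac12\omega_s^2$ for invariant $\mathrm{SU}(3)$~structures $(\omega_s,\Omega_s)$.

\emph{Case 1: $\Sigma=\CP$.} Here $\omega_s=a^2\omega_1+b^2\omega_2$ and $\Omega_s=ab^2e^{i\vartheta}\Omega$. The torsion-free equations force $\vartheta=0$ and
\[
(ab^2)'=a^2+2b^2,\qquad (a^2b^2)'=4ab^2=(b^4)'.
\]
Thus $b^4-a^2b^2=c$ is constant and $b'=a/b$. The period is $v=c[\omega_1\wedge\omega_2]$, and this class pairs nontrivially with $\zeta$ if $c\neq0$. Putting $r^3=ab^2$ gives $\ph=\ph_C+\frac{c}{3b^2}ds\wedge\zeta$. The orbit volume is proportional to $b^2(b^4-c)$. For $c>0$ this is the Bryant--Salamon structure on $\Lambda^2_-S^4$. For $c<0$ the inner end is at $b=0$. Near it $ds$ is comparable to $b^2db$ and the volume element to $b^4db$, which gives $\delta^{5/3}$.

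\emph{Case 2: $\Sigma=\SSS$.} The isotropy representation is $\mathbb C\otimes\R^3$, with $\Omega=\theta_1\theta_2\theta_3$. Invariant $3$-forms correspond to real cubic forms on $\mathbb C$, by evaluation on $(ze_1,ze_2,ze_3)$. Put $\Xi=\bar\theta_1\theta_2\theta_3+\theta_1\bar\theta_2\theta_3+\theta_1\theta_2\bar\theta_3$. The order three symmetry of $\Sigma$ multiplies $\Xi$ by $e^{2\pi i/3}$ and fixes $\omega^2$, which spans the invariant $4$-forms. So $\Xi$ is closed, and likewise coclosed. The closed invariant $3$-forms are therefore $x\real\Omega+\real(w\Xi)$, and $w\in\mathbb C\cong H^3(\Sigma)$ is the period.

We have $(\omega_s,\Omega_s)=A_s^*(\omega,\Omega)$ with $A_s\in\mathrm{GL}^+(2,\R)$, so $\omega_s=(\det A_s)\omega$. Comparing discriminants of the cubic forms $\real(z^3)$ and $x\real(z^3)+3|z|^2\real(wz)$ gives
\[
(\det A_s)^6=Q(x):=(x-|w|)^3(x+3|w|)-8x\,(|w|^3-\real w^3).
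\]
The equation $d\ph=0$ says that $w$ is constant and $x'=3Q^{1/6}$. Putting $r^3=x$ gives $\ph=\ph_C+\real(w\Xi)$. The orbit volume is proportional to $Q^{1/2}$, and $Q$ is convex for $x\ge|w|$. Let $\cB(\Sigma)=\{w^3\ge0\}$. For $w\notin\cB(\Sigma)$ we have $Q(|w|)<0$, so the largest root $x_0$ is simple. The distance to the inner end is then comparable to $(x-x_0)^{5/6}$ and the volume to $(x-x_0)^{4/3}$, which gives $\delta^{8/5}$. The Bryant--Salamon structure on $S^3\times\R^4$ is invariant and smooth, so it has $w\in\cB(\Sigma)$. Scaling and the order three symmetry produce all of $\cB(\Sigma)\setminus\{0\}$.
\end{proof}

The three rays are the three branches of Atiyah--Witten~\cite{AW}. The \emph{scale} of $N_v$ is $t(v)=|v|^{1/3}$ for $\SSS$ and $t(v)=|v|^{1/4}$ for $\CP$. Along a ray the $N_v$ differ by dilation. Fix $R_0$ so large that $\ph_v$ is defined and close to $\ph_C$ on $r\ge\frac12R_0t(v)$. Choose a smooth positive function $\varrho$ on $N_v$, compatible with dilation and equal to $r$ on $r\ge R_0t(v)$. We will use three elementary observations.
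\begin{itemize}
\item An automorphism $g$ of $(C,\ph_C)$ satisfies $g^*\ph_v=\ph_{g^*v}$, by (a). So it extends to an isomorphism $N_{g^*v}\to N_v$.
\item If $v'$ is close to $v$ on the same ray, then cutting off a dilation gives a diffeomorphism $N_{v'}\to N_v$. It is the identity on $r\ge2R_0t(v)$ and nearly preserves the $\G$~structures.
\item The image of $H^3(N_v)\oplus H^4(N_v)$ in the cohomology of $\Sigma$ is the line $\R v$, and the restriction map is injective.
\end{itemize}

\subsection{CS $\G$ manifolds and weighted spaces}\label{weightsec}

An end of a $\G$~manifold is \emph{CS} or \emph{AC} with cone $C$ if in some chart $\ph-\ph_C=O(r^{\gamma})$ as $r\to0$, or $\ph-\ph_C=O(r^{-\gamma})$ as $r\to\infty$, for some $\gamma>0$. A \emph{CS $\G$~manifold} $X$ is a compact space obtained by adding one point to each end of a connected $\G$~manifold $X^\circ$ with CS ends. Its holonomy is $\G$, because that of its cones is.

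Given a radius function $\varrho$, equal to $r$ on the ends, let $\cC^k_\delta$ be the weighted H\"older space with norm $\sum_{j\le k}\sup\varrho^{j-\delta}|\nabla^j\cdot|$ plus the corresponding $C^{1/2}$ seminorm of the $k^{\text{th}}$ derivative. We call the norm of $\cC^k_0$ \emph{scale-invariant}.

Let $P$ be an elliptic operator asymptotic to a homogeneous operator $P_C$ on $C$. A rate $\delta$ is \emph{critical} if $P_C$ annihilates a nonzero homogeneous section whose order has real part $\delta$. We use the following standard facts~\cite{LM,Ma}; see also~\cite[\S4]{KL}.
\begin{enumerate}[(W1)]
\item If $\delta$ is not critical, $P_C$ is an isomorphism on the spaces of rate $\delta$ over the whole cone. Hence $P$ has a right inverse of that rate far along an end. This needs only that the coefficients converge in the scale-invariant norm.
\item On a CS or AC manifold, $P$ is Fredholm at noncritical rates. Its image in $\cC^k_{\delta'}$ is the annihilator of the kernel of $P^*$ of rate $-7-\delta'$.
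\item Suppose $s$ has rate $\delta$ on a CS or AC end, and $Ps$ is as small as it would be for a better rate $\delta'$. Then the rate of $s$ improves up to $\delta'$ or to the first critical rate $\lambda$ on the way. In the second case $s$ is the sum of a solution of $P_Cs_0=0$ of order $\lambda$, possibly with logarithms, and a term of strictly better rate.
\end{enumerate}

\section{Analysis near a $\G$ cone}\label{analsec}

\subsection{Necks and ends}

For a point $q$ of a $\G$~limit space, let $\cD(q,r)$ be $r^{-1}$ times the pointed Gromov--Hausdorff distance from $B(q,r)$ to $B(o,r)\subset C$. It is continuous in $r$. Put $\theta_C=\cV(o,1)<1$. The two lemmas of this subsection follow the scheme of Cheeger--Tian~\cite{CT}.

\begin{lemma}\label{necklemma}
There is $\e_1>0$ with the following properties.
\begin{enumerate}[(a)]
\item If $B(q,1)$ is a ball about the vertex of a cone and $\cD(q,1)\le\e_1$, then that cone is $C$.
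\item For $\e\in(0,\e_1)$ there is $\kappa>0$ such that the following holds for every interval $J$. If $\cV(q,r)-\cV(q,2r)\le\kappa$ for all $r\in J$, and $\cD(q,r)\le\e_1$ for one $r\in J$, then $\cD(q,r)<\e$ on $J$.
\item Let $0\le r_1\ll r_2\le\infty$. If $\cD(q,r)$ is small on $(r_1,r_2)$, there is a chart $F$ on $\{2r_1<r<r_2/2\}\subset C$ for the corresponding annulus about $q$, with $\|F^*\ph-\ph_C\|_{\cC^k_0}$ small independently of $r_2/r_1$. If $\cD\to0$ as $r\to0$ or $r\to\infty$, then the error tends to zero there with all scale-invariant derivatives.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise a sequence of other cones converges to $C$. By (L2) their links are eventually Einstein manifolds converging smoothly to $\Sigma$. This contradicts Proposition~\ref{specprop}(b).

(b) By (L1) and (a), there is $\kappa$ such that $\cD(q,r)\le\e_1$ and $\cV(q,r)-\cV(q,2r)\le\kappa$ together imply $\cD(q,r)<\e$. Now use continuity in $r$.

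(c) By (L2) there are such charts on overlapping annuli of fixed ratio. By compactness each transition map is close to an automorphism of $(C,\ph_C)$. Compose the charts successively with these automorphisms, so that the transition maps are close to the identity, and interpolate with cutoff functions. The errors do not accumulate, because the automorphisms preserve $\ph_C$ exactly.
\end{proof}

\begin{lemma}\label{endlemma}
Let $Y$ be a $\G$~limit space. If $C$ is a tangent cone at $q$, then a punctured neighbourhood of $q$ is a smooth CS end. If $Y$ is complete and $C$ is a tangent cone at infinity, then the complement of a compact set is a smooth AC end.
\end{lemma}
\begin{proof}
We treat $r\to\infty$; the other case is the same. Since $\cV(q,r)$ is monotone, Lemma~\ref{necklemma} gives a chart in which $\ph-\ph_C\to0$. To obtain a rate we use the flow of a function with constant Laplacian, a device of Biquard--Hein~\cite{BH}.

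By Proposition~\ref{specprop}(c) and (W1), we can solve $\Delta u=-14$ on the end with $u-r^2=O(r^2)$. Every rescaled limit of $u-r^2$ is a harmonic function of rate $2$ on all of $C$, and so is zero. Thus $V=\frac12\nabla u$ is asymptotic to $r\partial_r$. By Lemma~\ref{idlemma}(a), $\eta=\Lie_V\ph-3\ph$ is a bounded, closed and coclosed form of type $27$.

Let $m(r)$ be the maximum of $|\eta|$ at radius $r$. We claim that for some $\Lambda$ and all large $r$,
\[
m(r)\le\tfrac12\sup\{m(r'):r/\Lambda\le r'\le\Lambda r\}.
\]
If not, normalized rescalings of $\eta$ converge to a nonzero bounded closed and coclosed form of type $27$ on all of $C$. By separation of variables it is homogeneous of order $0$, contrary to Proposition~\ref{specprop}(d). Iterating the claim gives $\eta=O(r^{-\gamma})$ for some $\gamma>0$.

Let $\Phi_s$ be the flow of $V$, which identifies the end with a half-cylinder. We have
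\[
\partial_s(e^{-3s}\Phi_s^*\ph)=e^{-3s}\Phi_s^*\eta .
\]
Hence $e^{-3s}\Phi_s^*\ph$ converges exponentially fast, with all derivatives, to a torsion-free structure on the cylinder for which $\nabla V=\mathrm{Id}$. This limit is a cone with Euler field $V$. It is a tangent cone of $Y$, so it is $(C,\ph_C)$. The resulting chart has a polynomial rate.
\end{proof}

\subsection{Extension of symmetries}

In this subsection $Y$ is a complete limit of $\G$~manifolds $(M_j,\ph_j)$ with tangent cone $C$ at infinity. By Lemma~\ref{endlemma} it has an AC end and compact singular set $S$. We regard elements of the Lie algebra $\mathfrak g$ of $G$ as vector fields on $C$. The exponent $\gamma>0$ may decrease from line to line.

\begin{prop}\label{symprop}
For $K\in\mathfrak g$ there is a vector field $Z_K$ on $Y_\reg$, bounded on bounded sets, such that $\Lie_{Z_K}\ph=0$ and $Z_K=K+O(r^{1-\gamma})$. The map $K\mapsto Z_K$ is a homomorphism of Lie algebras.
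\end{prop}
\begin{proof}
\emph{An approximate symmetry of the end.} We have $D(0,K)=O(r^{-\gamma})$. By (W1), with $\gamma$ generic, we can solve $D(f,K')=0$ on the end with $f$ and $K'-K$ of rate $1-\gamma$. The function $f$ is harmonic, so $df=O(r^{-5})$ by (W3) and Proposition~\ref{specprop}(c). Thus
\begin{equation}\label{Keq}
d^*K'=0,\qquad\curl K'=O(r^{-5}),\qquad\Delta K'=O(r^{-6}).
\end{equation}
Let $\eta=\Lie_{K'}\ph=O(r^{-\gamma})$. It is exact, and by~\eqref{lieeq} we have $d^*\eta=O(r^{-6})$. So (W3) applies to $d+d^*$.

If the leading term of $\eta$ has order $\lambda\in(-3,0)$, it equals $\Lie_{\nabla h_0}\ph_C$ with $h_0$ harmonic of order $\lambda+2$. By (W1), there is a harmonic function $h$ on the end with leading term $h_0$. Replacing $K'$ by $K'-\nabla h$ removes this term and preserves~\eqref{Keq} and $K'-K=O(r^{1-\gamma})$. After finitely many steps we reach order $-3$. The term of that order is a harmonic $3$-form on $\Sigma$, and it vanishes because $\eta$ is exact. There are no terms of order in $(-4,-3)$. Therefore
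\begin{equation}\label{Keq2}
\Lie_{K'}\ph=O(r^{-15/4}).
\end{equation}

\emph{Harmonic extension.} Fix a large $R_1$ and a cutoff function $\chi$ that vanishes for $r\le R_1$ and equals $1$ for $r\ge2R_1$. Let $R\gg R_1$. For $j$ large depending on $R$, we regard $\{R_1\le r\le R\}$ as part of $M_j$. There~\eqref{Keq2} and the bound on $\Delta K'$ hold for $\ph_j$, with constants independent of $R$ and $j$. Let $U_R\subset M_j$ be the compact domain bounded by $r=R$. Solve $\Delta Z=0$ on $U_R$ with $Z=K'$ on the boundary.

The function
\[
w(r)=\int_r^\infty s^{-6}\int_{R_1}^s\tau^{5/4}\,d\tau\,ds,
\]
extended by a constant inside $r=R_1$, is $C^{1,1}$ and $\lesssim r^{-11/4}$. It satisfies $\Delta w\ge\frac12r^{-19/4}$ for $r>R_1$. By Kato's inequality and the maximum principle,
\begin{equation}\label{barriereq}
|Z-\chi K'|\lesssim w .
\end{equation}
Now put $\eta=\Lie_Z\ph_j$ and $U=U_{R/2}$. Interior estimates give $|\eta|\lesssim R^{-15/4}$ on $\partial U$. The section $D(0,Z)$ is harmonic, so by~\eqref{lieeq} and the maximum principle, $|\pi_1\eta|+|\pi_7\eta|\lesssim R^{-15/4}$ throughout $U$. Since $\Vol U\lesssim R^7$, we get
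\[
\int_U|\pi_1\eta|^2+|\pi_7\eta|^2\lesssim R^{-1/2}.
\]
Both $\eta=d(Z\hk\ph_j)$ and $L\eta=d(Z\hk\psi_j)$ are exact. On $\partial U$ choose a primitive $\alpha$ of $\eta$ with $|\alpha|\lesssim R^{-11/4}$. It differs from $Z\hk\ph_j$ by a closed form, so Stokes's theorem gives
\[
\int_U\tfrac43|\pi_1\eta|^2+|\pi_7\eta|^2-|\pi_{27}\eta|^2=\int_U\eta\wedge L\eta=\int_{\partial U}\alpha\wedge L\eta .
\]
The last integral is $\lesssim R^{6-11/4-15/4}=R^{-1/2}$ in absolute value. Hence $\int_U|\eta|^2\lesssim R^{-1/2}$. Let $j\to\infty$ and then $R\to\infty$. By~\eqref{barriereq} and elliptic estimates, the fields $Z$ subconverge on $Y_\reg$ to the required $Z_K$.

\emph{The bracket.} It suffices to show that a Killing field $Z$ on $Y_\reg$ with $Z=O(r^{1-\gamma})$ is zero. If not, it is nonzero on the end, since $Y_\reg$ is connected. Let $r_j$ be a radius at which $r^{-1+\gamma/2}|Z|$ attains its maximum over $r\ge j$. Rescale by $r_j$ and normalize. The Killing equation is of finite type, so we obtain in the limit a nonzero Killing field on $C$ that is $O(r^{1-\gamma/2})$ at infinity. But a Killing field on $C$ preserves $|\mathrm{Rm}|$, which is a nonzero multiple of $r^{-2}$. It therefore comes from $\Sigma$ and grows linearly, a contradiction.
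\end{proof}

\begin{lemma}\label{flowlemma}
The vector fields $Z_K$ are complete on $Y_\reg$.
\end{lemma}
\begin{proof}
They grow linearly, so a trajectory can end in finite time only by approaching $S$. Fix $T>0$, a point $x\in Y_\reg$, and a small convex ball $B=B(x,\rho)$ with $\cV(x,\rho)>1-\e_0$. Let $B_\delta\subset B$ consist of the points whose trajectories come within $\delta$ of $S$ by time $T$, and let $B'=\bigcap_\delta B_\delta$. We must show that $x\notin B'$.

For small $\delta$, a trajectory from $B_\delta$ spends time $\gtrsim\delta$ in the $2\delta$-neighbourhood of $S$. The flow preserves volume, so Fubini's theorem and (L3) give $\Vol B_\delta\lesssim\delta^2$. The flow also preserves lengths. So if $y\notin B_\delta$, a segment of length less than $\delta/2$ starting at $y$ flows for the whole time $T$. Thus
\begin{equation}\label{badeq}
\{y\in B:d(y,B')<\delta/2\}\subset B_\delta\qquad\text{for every }\delta>0 .
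\end{equation}
It follows that the relatively closed set $B'$ has dimension at most $5$. Removing it changes neither the volume of $B$ nor its path metric. So the flow $\Phi_\tau$, for $\tau\le T$, is $1$-Lipschitz and volume preserving on $B\setminus B'$.

For $y\in B\setminus B'$ close to $x$, we deduce that $\cV(\Phi_\tau y,\rho+d(x,y))\ge1-\e_0$. By (L2) the trajectory of $y$ stays at distance at least $\e_0\rho$ from $S$. Letting $y\to x$ and using~\eqref{badeq} with $\delta=\e_0\rho/2$ gives $x\notin B'$.
\end{proof}

\subsection{Classification of bubbles}

\begin{thm}\label{bubblethm}
A complete $\G$~limit space $Y$ with $C$ as a tangent cone at infinity is isomorphic to $N_v$ for some $v\in\cB(\Sigma)$.
\end{thm}
\begin{proof}
By Proposition~\ref{symprop}, Lemma~\ref{flowlemma} and Palais's theorem~\cite{Pa}, the group $G$ acts on $Y_\reg$ preserving $\ph$. After rescaling, the action converges at infinity to the standard action on $C$. So the stabilizer of a distant point lies in a small neighbourhood of a conjugate of $H$, and is therefore conjugate to a subgroup of $H$~\cite{MZ}. No orbit is open, as $G$ is compact and $Y_\reg$ is not. Since $H$ is connected, the distant orbits are copies of $G/H$. Their $\mathrm{SU}(3)$~structures approach the nearly K\"ahler one after scaling.

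Thus the action has cohomogeneity one. By Proposition~\ref{odeprop}(b), the union of the principal orbits is $((r_*,\infty)\times\Sigma,\ph_v)$ for some $v$ and some $r_*\ge r_v$. There are three possibilities at the inner end.

It may close up at an exceptional orbit. Then the orbit volume has a positive limit and its derivative tends to zero, which Proposition~\ref{odeprop}(c) excludes. It may close up at a singular orbit. Otherwise the inward normal geodesics end on $S$. In the last two cases the $\delta$-neighbourhood of the inner end has volume $\lesssim\delta^2$, using (L3) in the last case. This rules out $r_*>r_v$, and by Proposition~\ref{odeprop}(d) it rules out $v\notin\cB(\Sigma)$. Taking metric completions gives $Y=N_v$.
\end{proof}

\subsection{Canonical neighbourhoods}

\begin{thm}\label{canonthm}
For every $k$ and $\e>0$ there is $\delta>0$ with the following property. Let $q$ be a point of a $\G$~manifold $(M,\ph)$ with $\cD(q,4)<\delta$. Then there are $v\in\cB(\Sigma)$ with $0<t(v)<\e$, and an embedding $F$ of $\{\varrho\le1\}\subset N_v$ into $M$ whose image contains $B(q,\frac12)$, such that
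\[
\|F^*\ph-\ph_v\|_{\cC^k_0}<\e
\]
and $F^*\ph$ has period $v$.
\end{thm}
\begin{proof}
Consider a sequence $(M_j,q_j)$ with $\cD(q_j,4)\to0$. It suffices to find $v$ and $F$ along a subsequence. Take $\kappa<1-\theta_C$ at most half the constant of Lemma~\ref{necklemma}(b) for $\e_1/2$. For $y\in\overline{B}(q_j,1)$ let
\[
s(y)=\sup\{r\le1:\cV(y,r)\ge\theta_C+\kappa\}.
\]
As $M_j$ is smooth, $\inf s>0$. Choose $y_j$ with $s_j:=s(y_j)\le2\inf s$. By volume convergence $s(q_j)\to0$, while $s$ is bounded below on compact subsets of $C\setminus\{o\}$. So $s_j\to0$ and $y_j\to o$.

For $s_j\le r\le2$ we have $\theta_C-o(1)\le\cV(y_j,r)\le\theta_C+\kappa$. By Lemma~\ref{necklemma}(b), $\cD(y_j,r)\le\e_1$ on $[s_j,1]$. A subsequence of $(s_j^{-1}M_j,y_j)$ therefore converges to a complete limit space $Y$ whose tangent cone at infinity is $C$, by Lemma~\ref{necklemma}(a). Theorem~\ref{bubblethm} gives $Y=N_{v_0}$. By the choice of $y_j$, every $y\in Y$ has $\cV(y,\frac12)\ge\theta_C+\kappa$. So $Y\ne C$. Hence $Y$ is smooth, and the convergence is smooth.

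The volume ratio of $Y$ tends to $\theta_C$ at infinity. So if $\Lambda_j\to\infty$, then $\cV(y_j,r)\to\theta_C$ uniformly on $[\Lambda_js_j,3]$, and $\cD(y_j,r)\to0$ uniformly there. Lemma~\ref{necklemma}(c) gives a chart on this neck. If $\Lambda_j\to\infty$ slowly, smooth convergence gives a chart from $\{\varrho\le10\Lambda_j\}\subset N_{v_0}$, rescaled by $s_j$. In both charts the error tends to zero in $\cC^k_0$. On the overlap they differ by nearly an automorphism of the cone. Absorbing this automorphism into the neck chart and interpolating gives $F$, with $N_v$ the rescaling of $N_{v_0}$.

The period of $F^*\ph_j$ lies in $\R v$, and integration over the zero section shows that it is $(1+o(1))v$. We replace $v$ by this period, using the diffeomorphisms of Section~\ref{invsec}.
\end{proof}

\section{The moduli space near a $\G$ conifold}\label{modulisec}

\subsection{Periods and the main theorem}

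Let $(X,\ph_X)$ be a CS $\G$~manifold with singular points $x_1,\dots,x_n$, where $n\ge1$ and each link $\Sigma_i$ is $\CP$ or $\SSS$. By Lemma~\ref{endlemma}, this includes every compact $\G$~limit space each of whose singular points has one of our cones as a tangent cone. After scaling, the charts are defined for $r\le2$, with $\ph_X-\ph_C=O(r^\nu)$. Let $X_0$ be the complement of the sets $\{r<1\}$, so that $\partial X_0=\bigsqcup\Sigma_i$. Let $\Upsilon^k:H^k(X_0)\to H^k(\partial X_0)$ be restriction.

\begin{defn}
Put $\cW=H^3(X_0)\oplus\im\Upsilon^4$. For $p=(p_3,p_4)\in\cW$, let $v_i(p)$ be its restriction to $\Sigma_i$. Define
\[
\cP=\{p:v_i(p)\in\cB(\Sigma_i)\text{ for all }i\},\qquad\cP^\circ=\{p\in\cP:v_i(p)\ne0\text{ for all }i\}.
\]
The \emph{period} of a $\G$~manifold $(M,\ph)$ with respect to an embedding $F:X_0\to M$ is
\[
\big([F^*\ph-\ph_X],\ \Upsilon^4[F^*\psi]\big)\in\cW .
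\]
\end{defn}

An element $f$ of the compact group $\Gamma=\mathrm{Isom}(X)$ satisfies $f^*\ph_X=\pm\ph_X$. It acts on $\cW$ by $f\cdot p=(\pm f^*p_3,f^*p_4)$. Nearby isometries act in the same way on cohomology, so $\Gamma$ acts through a finite group.

\begin{thm}\label{mainthm}
The space $X$ lies in $\overline\cM$ if and only if $\cP^\circ\ne\emptyset$. In that case there are spaces $M(p)$, defined for $p\in\overline{\cP^\circ}$ near $0$ and with $M(0)=X$, such that the following hold.
\begin{enumerate}[(a)]
\item The map $p\mapsto M(p)$ induces a homeomorphism from a neighbourhood of $0$ in $\overline{\cP^\circ}/\Gamma$ onto a neighbourhood of $X$ in $\overline\cM$.
\item Topologically, $M(p)$ is $X$ with a neighbourhood of each $x_i$ replaced by $N_{v_i(p)}$. If $p\in\cP^\circ$, it is a smooth manifold with holonomy $\G$ and period $p$. Otherwise it is a CS $\G$~manifold, whose singular points are the $x_i$ with $v_i(p)=0$, with the same cones as before.
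\end{enumerate}
\end{thm}

\subsection{Proof of the main theorem}

The proof has five steps.
\begin{enumerate}[{\it Step 1:}]
\item We construct closed $\G$~structures $\ph_p$, and show that every $\G$~manifold near $X$ is close to one of them.
\item We construct a uniformly bounded approximate right inverse of the linearized equation.
\item We deform every closed $\G$~structure near $\ph_p$ to a torsion-free one.
\item We show that the torsion-free structure with period $p$ is unique.
\item We pass to the closure and divide by $\Gamma$.
\end{enumerate}
We fix $k=4$, and write $v_i=v_i(p)$ and $t_i=t(v_i)$. No relation between the sizes of the $t_i$ is assumed. The symbol $o(1)$ refers to $p\to0$.

\subsubsection{Step 1: The glued structures}

Let $\chi(r)$ be a cutoff function equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. On the $i^{\text{th}}$ end, radial integration gives $\ph_X=\ph_C+d\alpha_i$ with $\alpha_i=O(r^{1+\nu})$. Choose closed $3$-forms $\mu(p_3)$ on $X^\circ$, linear in $p_3$ and representing it, that equal harmonic $3$-forms on the links for $r\le2$. Let $I$ be the set of $i$ with $\Sigma_i=\CP$. For small $p\in\cP$ define
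\[
\ph_p=\begin{cases}\ph_X+\mu(p_3)+\sum_{i\in I}d(\chi f_{v_i}\zeta)&\text{on }X_0,\\[2pt]
\ph_{v_i}+d\big((1-\chi(r/\sqrt{t_i}))\,\alpha_i\big)&\text{on }\{\varrho\le1\}\subset N_{v_i}.\end{cases}
\]
If $t_i=0$, we read $\chi(r/\sqrt{t_i})$ as $0$ and omit the vertex. This is a closed $\G$~structure on a manifold $M_p$, which is compact exactly when $p\in\cP^\circ$. The radius functions fit together to a function $\varrho$ on $M_p$. In scale-invariant norms of every order,
\begin{equation}\label{modeleq}
|\ph_p-\ph_X|\lesssim|p|+(t_i/r)^3\ \text{ for }r\ge R_0t_i,\qquad|\ph_p-\ph_{v_i}|\lesssim\varrho^\nu\ \text{ for }\varrho\le1 .
\end{equation}
In particular $\|d\Theta(\ph_p)\|_{\cC^k_{-1}}=o(1)$.

Suppose that compact $\G$~manifolds $M_j$ converge to $X$. By (L2), after passing to a subsequence, the convergence is realized by embeddings $F_j$ of larger and larger compact subsets of $X^\circ$. After replacing $\ph_j$ by $-\ph_j$ if necessary, $F_j^*\ph_j\to\ph_X$. Let $p_j$ be the period with respect to $F_j$.

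\begin{prop}\label{closeprop}
We have $p_j\to0$, and $p_j\in\cP^\circ$ for large $j$. There are diffeomorphisms $M_{p_j}\to M_j$, equal to $F_j$ on $X_0$, under which $\|\ph_j-\ph_{p_j}\|_{\cC^{k+1}_0}\to0$.
\end{prop}
\begin{proof}
The first claim holds because $\psi_X$ is exact on the links. Let $r_j\to0$ slowly enough that two things hold. First, $F_j^*\ph_j-\ph_X\to0$ in $\cC^{k+1}_0$ on $\{r\ge r_j/10\}$. Second, $\cD(q_{ij},4r_j)\to0$ for suitable points $q_{ij}\to x_i$.

Theorem~\ref{canonthm} at scale $r_j$ gives charts from $\{\varrho\le r_j\}\subset N_{v_{ij}}$, with $0<t(v_{ij})=o(r_j)$. Near $r=r_j/2$, each differs from $F_j$ by nearly an automorphism $g$ of the cone. We absorb $g$ into this chart, which replaces $v_{ij}$ by $g^*v_{ij}$, and interpolate. Then $v_{ij}$ is the period on $\Sigma_i$, so $v_{ij}=v_i(p_j)$. The estimate follows from~\eqref{modeleq}.
\end{proof}

\subsubsection{Step 2: The linearized equation}

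On $X^\circ$ and on $N_v$, for $v\ne0$, consider the formally self-adjoint elliptic operator
\[
P:\cC^{k+4}_{-6}(\Lambda^2_{14})\to\cC^k_{-1}(\Lambda^2_{14}),\qquad P\sigma=\Delta(\varrho^9\Delta\sigma)+\pi_{14}d(\varrho^7d^*\sigma).
\]
By Lemma~\ref{idlemma}(b),
\begin{equation}\label{Peq}
P\sigma=\pi_{14}(*dLd\alpha-dZ),\quad\text{where }\alpha=\varrho^9\Delta\sigma\in\cC^{k+2}_1,\quad Z=c_0d^*\alpha-\varrho^7d^*\sigma\in\cC^{k+1}_0 .
\end{equation}
For $i\in I$ let $\beta_i=d\chi\wedge\zeta$ on the $i^{\text{th}}$ end. This closed $3$-form is supported in $X_0$ and is exact there.

\begin{lemma}\label{Plemma}
The operator $P$ is Fredholm, and its image is the annihilator of its kernel $\cK$. On $N_v$ we have $\cK=0$. On $X^\circ$ the elements of $\cK$ are $O(r^{-4})$. The subspace $\cH\subset\cK$ of forms $L^2$-orthogonal to all $*dL\beta_i$ consists of closed and coclosed forms that are $O(r^{-2})$.
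\end{lemma}
\begin{proof}
Suppose $P_C\sigma=0$, with $\sigma$ homogeneous of order $\lambda$ and $\real\lambda=-6$. Integrate by parts over $1\le r\le2$. The two boundary terms cancel by homogeneity, leaving $\int r^9|\Delta\sigma|^2+r^7|d^*\sigma|^2=0$. So $\sigma=0$ by Lemma~\ref{twoformlemma}. Thus $-6$ is not critical, and (W2) gives the first claim. Elements of $\cK$ have a rate strictly better than $-6$, so the same integration by parts gives $\Delta\sigma=0$ and $d^*\sigma=0$.

On $N_v$, such a form is closed, coclosed and in $L^2$. The space of these is isomorphic to $H^2_{\mathrm{cs}}(N_v)=0$, by~\cite{Lo}; see~\cite[\S4.5]{KL}.

On $X^\circ$, apply (W3) to $\Delta$. If $\sigma$ had a leading term of order less than $-3$, the coefficient of its highest power of $\log r$ would contradict Lemma~\ref{twoformlemma}. So $\sigma=O(r^{-3-\e})$ for all $\e>0$. The form $\eta=d\sigma$ is closed, coclosed and of type $27$. By Proposition~\ref{specprop}(d), $\eta=a_ir^{-2}dr\wedge\zeta+O(r^{-4+\gamma})$ at $x_i$. For $i\in I$ we have
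\[
\int\sigma\wedge dL\beta_i=-\int\beta_i\wedge L\eta=\int d\chi\wedge\zeta\wedge*\eta=\pm\int_{\Sigma_i}\zeta\wedge*\eta=\pm a_i\int_{\Sigma_i}|\zeta|^2 .
\]
So for $\sigma\in\cH$ there is no term of order $-4$. There is no term of order $-3$ either, as $\eta$ is exact. Hence $\eta=O(r^{-3+\gamma})$. The boundary term $\int\sigma\wedge*\eta$ at radius $r$ is then $O(r^{\gamma-\e})$, so Stokes's theorem gives $\eta=0$. Finally $\sigma=O(r^{-2})$ by (W3) and Proposition~\ref{specprop}(d).
\end{proof}

Fix a nonzero smooth function $\chi_*\ge0$ supported in the interior of $X_0$. By unique continuation, $\int\chi_*|\sigma|^2\gtrsim\|\sigma\|^2$ on $\cH$. Let $I_p=\{i\in I:t_i>0\}$. For $i\in I_p$ and a $4$-form $\beta$, put
\[
\ell_i(\beta)=t_i^{-4}\int_{r=R_0t_i}\beta\wedge\zeta .
\]
These functionals are uniformly bounded on $\cC^0_0$. On $M_p$ define
\[
\mathcal U_p=\cC^{k+2}_1(\Lambda^2)\oplus\cC^{k+1}_0(\Lambda^1)\oplus\R^I\oplus\cH,\qquad\mathcal Y_p=\cC^k_{-1}(\Lambda^2_{14})\oplus\R^{I_p}.
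\]
For $u=(\alpha,Z,b,\sigma)\in\mathcal U_p$ put $\xi(u)=d\alpha+\sum b_i\beta_i$. For a closed $\G$~structure $\ph$ near $\ph_p$, define
\begin{equation}\label{Feq}
\cF_\ph(u)=\Big(\pi_{14}\big(*d\Theta(\ph+\xi(u))-dZ-\chi_*\sigma\big),\ \ \ell_i\big(\Theta(\ph+\xi(u))-\psi_{v_i}\big)_{i\in I_p}\Big).
\end{equation}
Here $*$ and $\pi_{14}$ are those of $\ph_p$. The unknowns $dZ$ and $\sigma$ are auxiliary, and we will show in Step~3 that they vanish.

\begin{prop}\label{inverseprop}
There are uniformly bounded linear maps $R_p:\mathcal Y_p\to\mathcal U_p$ with $\|D\cF_{\ph_p}(0)R_p-\mathrm{Id}\|=o(1)$. If $p_j\to p$, and $y_j\in\mathcal Y_{p_j}$ are bounded and converge locally to $y\in\mathcal Y_p$, then $R_{p_j}y_j\to R_py$ locally.
\end{prop}

Here compact subsets of $M_p$ are identified with subsets of $M_{p_j}$ as in Section~\ref{invsec}. Local convergence is in the $C^m$ norms without their H\"older parts, and components indexed by $i\notin I_p$ are ignored.

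\begin{proof}
We first solve on the pieces. On $X^\circ$ the linearization is
\[
u\mapsto\pi_{14}(*dL\xi(u)-dZ-\chi_*\sigma).
\]
An element of $\cK$ orthogonal to all $*dL\beta_i$ and to $\chi_*\cH$ is zero. So we can choose $b$ and $\sigma$ linearly in the pairings of the right hand side with $\cK$, in such a way that what remains lies in the image of $P$. We then apply~\eqref{Peq} to the unique preimage orthogonal to $\chi_*\cK$. This gives a bounded right inverse $R_X$.

On $N_v$ with $t(v)=1$, the operator $P$ is invertible, and~\eqref{Peq} gives a right inverse. For $\CP$ we must also prescribe $\ell(Ld\alpha)$. In that case $H^3(N_v)=0$, so $\ph_v=d\alpha_v$, and we may take $\alpha_v=O(r)$. The form $Ld\alpha_v=\frac43\psi_v$ is closed and $\ell(\psi_v)\ne0$. So adding a multiple of $\alpha_v$ achieves this. By dilation we obtain right inverses $R_v$ for all $v$, with norms independent of $t(v)$.

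Both $R_X$ and $R_v$ are continuous for bounded local convergence. Indeed the pairings with $\cK$ converge by dominated convergence, and the normalized preimages under $P$ converge by Arzel\`a--Ascoli and uniqueness.

Choose cutoffs on the $i^{\text{th}}$ neck that are fixed functions of $\log\varrho/\log t_i$, as follows.
\begin{itemize}
\item $\chi_i=1$ for $\varrho\le t_i^{0.6}$ and $\chi_i=0$ for $\varrho\ge t_i^{0.4}$. Put $\chi_0=1-\sum\chi_i$.
\item $\tilde\chi_i=1$ for $\varrho\le t_i^{0.3}$ and $\tilde\chi_i=0$ for $\varrho\ge t_i^{0.2}$.
\item $\tilde\chi_0=0$ for $\varrho\le t_i^{0.8}$ and $\tilde\chi_0=1$ for $\varrho\ge t_i^{0.7}$.
\end{itemize}
If $t_i=0$, then $\chi_i=\tilde\chi_i=0$. Identifying the nearby bundles $\Lambda^2_{14}$ by projection, set
\[
R_p(y,a)=\tilde\chi_0R_X(\chi_0y)+\sum_i\tilde\chi_iR_{v_i}(\chi_iy,a_i),
\]
where the outer cutoffs multiply only $\alpha$ and $Z$. By~\eqref{modeleq}, on the support of each term $\ph_p$ is $o(1)$-close to the corresponding torsion-free structure. The terms involving derivatives of the cutoffs have operator norm $\lesssim|\log t_i|^{-1}$. The first term does not affect the $\ell_i$. This proves the estimate. The continuity follows from that of $R_X$ and $R_v$, since a term with $t_i(p_j)\to0$ eventually vanishes on each compact set.
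\end{proof}

\subsubsection{Step 3: Deforming to a torsion-free structure}

The map $\Theta$ is smooth on a uniform ball about $\ph_p$ in $\cC^{k+1}_0$. So if $\|\ph-\ph_p\|_{\cC^{k+1}_0}\le\e$, then
\[
\|\cF_\ph(0)\|\lesssim\e+o(1),\qquad\|D\cF_\ph(u)-D\cF_{\ph_p}(0)\|\lesssim\e+\|u\| .
\]
For small $\e$ and $p$, the map $y\mapsto y-\cF_\ph(R_py)$ is therefore a $\frac12$-contraction of a ball of fixed radius in $\mathcal Y_p$. Its fixed point $y$ depends smoothly on $\ph$, and $\|y\|\le2\|\cF_\ph(0)\|$. We put
\[
\mathcal S_p(\ph)=\ph+\xi(R_py).
\]

\begin{prop}\label{existprop}
There is $\e>0$ such that the following holds for all small $p\in\cP^\circ$. If $\ph$ is closed, $\|\ph-\ph_p\|_{\cC^{k+1}_0}\le\e$, and $\ph-\ph_p$ is exact on $X_0$, then $\mathcal S_p(\ph)$ is torsion-free, with holonomy $\G$ and period $p$.
\end{prop}
\begin{proof}
Write $\tilde\ph=\mathcal S_p(\ph)$ and $R_py=(\alpha,Z,b,\sigma)$. Let $\tau=*d\Theta(\tilde\ph)$. Norms, stars and projections are those of $\ph_p$. We have
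\begin{equation}\label{taueq}
\pi_{14}\tau=\pi_{14}dZ+\chi_*\pi_{14}\sigma,\qquad|\pi_7\tau|\le\tfrac1{10}|\pi_{14}\tau|,
\end{equation}
where the inequality follows from~\eqref{bianchieq} because $\tilde\ph$ is closed and close to $\ph_p$.

We first bound $dZ$, by an argument of Joyce~\cite[\S10.3]{J}. Since $\int dZ\wedge dZ\wedge\ph_p=0$, equation~\eqref{twoformeq} gives $\|\pi_{14}dZ\|^2=2\|\pi_7dZ\|^2$. Also $\tau$ is $L^2$-orthogonal to $dZ$. Hence
\[
\|\pi_{14}dZ\|^2=-\int\langle\pi_7\tau,\pi_7dZ\rangle-\int\langle\chi_*\sigma,\pi_{14}dZ\rangle .
\]
Together with~\eqref{taueq}, this gives
\begin{equation}\label{dZeq}
\|dZ\|+\|\tau\|\lesssim\|\sigma\| .
\end{equation}

Next we show that $\sigma=0$. The forms $\sigma$ and $*_X\sigma$ on $X^\circ$ are closed and $O(r^{-2})$. On the $i^{\text{th}}$ end, $\sigma-q_i\zeta$ is exact for some $q_i\in\R$, and $*_X\sigma$ is exact since $H^5(\Sigma_i)=0$. We cut off their primitives on an annulus of small radius $\rho$, where they have size $\lesssim\rho^{-1}\|\sigma\|$. This gives a closed $2$-form $\sigma'$ equal to $q_i\zeta$ for $r\le\rho$, and a closed $5$-form $\sigma''$ vanishing for $r\le\rho$, with
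\[
\|\sigma'-\sigma\|+\|\sigma''-*_X\sigma\|\lesssim\rho^{3/2}\|\sigma\| .
\]
Let $E\subset M_p$ be the part where $r\ge R_0t_i$ on every end, and take $p$ so small that $R_0t_i<\rho$. By Stokes's theorem and the second component of~\eqref{Feq},
\[
\int_E\sigma'\wedge d\Theta(\tilde\ph)=\pm\sum_{i\in I}q_i\int_{\Sigma_i}\zeta\wedge v_i=\pm\int_{\partial X_0}\sigma\wedge p_4=0 .
\]
The last equality holds because $p_4\in\im\Upsilon^4$. Also $\int dZ\wedge\sigma''=0$.

Extend $\sigma|_E$ and $\sigma'|_E$ by zero to $M_p$. On $E$ the structures $\ph_p$ and $\ph_X$ are uniformly equivalent, and $\ph_p\to\ph_X$ pointwise. So $\|\pi_7\sigma\|$ and $\|*\sigma-*_X\sigma\|$ are $o(1)\|\sigma\|$. Pairing~\eqref{taueq} with $\sigma$ and using~\eqref{dZeq}, we find
\[
\|\sigma\|^2\lesssim\int\chi_*|\pi_{14}\sigma|^2=\int\langle\tau,\pi_{14}\sigma-\sigma'\rangle-\int\langle dZ,\pi_{14}\sigma-*\sigma''\rangle\lesssim(\rho^{3/2}+o(1))\|\sigma\|^2 .
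\]
Choosing $\rho$ and then $p$ small gives $\sigma=0$. By~\eqref{dZeq}, $\tau=0$, so $\tilde\ph$ is torsion-free.

The first component of its period is $p_3$, since $\xi(u)$ is exact on $X_0$. The second is $p_4$, by~\eqref{Feq}. Near the zero section of $N_{v_1}$, the structure is close to a Bryant--Salamon one on a simply connected domain. So it has no parallel $1$-form there, and its holonomy is $\G$.
\end{proof}

For small $p\in\cP$, let $M(p)$ be the metric completion of $(M_p,\mathcal S_p(\ph_p))$. Then $M(0)=X$, and $\|\mathcal S_p(\ph_p)-\ph_p\|_{\cC^{k+1}_0}=o(1)$. The torsion-free structures above are of class $C^{k+1}$. They are smooth in harmonic coordinates~\cite{DK}, and isometries between them are smooth in those coordinates.

\subsubsection{Step 4: Uniqueness}

\begin{prop}\label{uniqueprop}
If $\e$ and $p\in\cP^\circ$ are small, every torsion-free $\G$~structure $\ph'$ on $M_p$ with period $p$ and $\|\ph'-\ph_p\|_{\cC^{k+1}_0}\le\e$ is isomorphic to $M(p)$.
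\end{prop}
\begin{proof}
For $s\in[0,1]$ let $\ph^s=\mathcal S_p(\ph_p+s(\ph'-\ph_p))$. By Proposition~\ref{existprop} this is a differentiable path of torsion-free structures, all with period $p$. It starts at $M(p)$. It ends at $\ph'$, because $\cF_{\ph'}(0)=0$. We show that it is tangent to the orbit of the diffeomorphism group.

Fix $s$ and write $\ph=\ph^s$. We use two facts from~\cite[\S2.3]{KL}. First, the operator $Y\mapsto\pi_7d^*\Lie_Y\ph$ is identified with $dd^*+\frac23d^*d$, which is invertible since the holonomy is $\G$. So there is a unique $Y_s$ with
\[
\partial_s\ph^s=\Lie_{Y_s}\ph+\eta,\qquad\pi_7d^*\eta=0 .
\]
Second, a closed form with $\pi_7d^*\eta=0$ has harmonic components of types $1$ and $7$. Thus $\eta=c\ph+\eta_{27}$ with $c$ constant.

Because the period is constant, $\eta$ is exact on $X_0$, and $L\eta$ is closed and is exact on $\partial X_0$. We claim that $\int\eta\wedge\beta=0$ for every closed $4$-form $\beta$ that is exact on $\partial X_0$. Indeed, $\eta$ is cohomologous to a form supported in the pieces $N_{v_i}$, and $\beta$ is exact on these pieces by Section~\ref{invsec}.

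Let $\mathsf v$ be the volume. Taking $\beta=L\eta$ gives $\|\eta_{27}\|^2=\frac{28}3c^2\mathsf v$, so $\|\eta\|^2=\frac{49}3c^2\mathsf v$. Near the $x_i$, the form $\psi_X$ has a primitive that is $O(r)$. Cutting it off gives a closed form $\beta$, compactly supported in $X^\circ$ and as close as we like to $\psi_X$ in $L^2$. For small $\e$ and $p$ we then have $\|\psi-\beta\|^2\le\mathsf v$, and
\[
7|c|\mathsf v=\Big|\int\eta\wedge(\psi-\beta)\Big|\le\tfrac7{\sqrt3}|c|\mathsf v .
\]
So $c=0$ and $\eta=0$. The flow of $-Y_s$ now gives an isomorphism from $\ph^0$ to $\ph^1$.
\end{proof}

\subsubsection{Step 5: Passing to the closure}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
\emph{Continuity.} Let $p_j\to p$ in $\cP$, with $p$ small. The fixed points $y_j$ defining $M(p_j)$ are small in $\mathcal Y_{p_j}$, so a subsequence converges locally to a small $y\in\mathcal Y_p$. By Proposition~\ref{inverseprop}, $\cF_{\ph_p}(R_py)=0$. So $y$ is the fixed point defining $M(p)$, and the $\G$~structures converge locally. The metrics are uniformly equivalent to the glued ones, so the part of $M_{p_j}$ inside radius $r\ge R_0t_i$ has diameter $\lesssim r$. Hence $M(p_j)\to M(p)$ in the Gromov--Hausdorff distance.

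If $\cP^\circ\ne\emptyset$, then $0\in\overline{\cP^\circ}$, so $X\in\overline\cM$. The converse is part of Proposition~\ref{closeprop}.

\emph{Proof of (b).} For $p\in\cP^\circ$ this is Proposition~\ref{existprop}. For other $p\in\overline{\cP^\circ}$, the space $M(p)$ is a $\G$~limit space by continuity. It is regular away from the $x_i$ with $t_i=0$. Near such a point its metric is uniformly close to that of the cone. By Lemma~\ref{necklemma}(a) its tangent cone is that cone, and by Lemma~\ref{endlemma} it is CS.

\emph{Proof of (a).} Propositions~\ref{closeprop} and~\ref{uniqueprop} give the following statement.
\begin{itemize}
\item[$(*)$] If $M_j\in\cM$ converge to $X$, with periods $p_j$ as in Step~1, then $M_j$ is isometric to $M(p_j)$ for large $j$.
\end{itemize}
Hence, for each small $\delta$, every element of $\cM$ close enough to $X$ equals $M(p)$ for some $p\in\cP^\circ$ with $|p|\le\delta$. By continuity and compactness, the image of $\overline{\cP^\circ}\cap\{|p|\le\delta\}$ contains a neighbourhood of $X$ in $\overline\cM$.

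Let $p_j\to0$ in $\cP^\circ$ and let $f\in\Gamma$. Composing the natural embeddings into $M(p_j)$ with $f$, and adjusting the sign of the $3$-form, changes the period to $f\cdot p_j$. So $f\cdot p_j\in\cP^\circ$, and $M(p_j)$ is isometric to $M(f\cdot p_j)$ for large $j$, by $(*)$. As $\Gamma$ acts through a finite group, it preserves the cone $\cP^\circ$, and $p\mapsto M(p)$ is $\Gamma$-invariant near $0$. By continuity the same is true on the closure.

Conversely, suppose that $p_j,p_j'\to0$ in $\overline{\cP^\circ}$ and that there are isometries $M(p_j')\to M(p_j)$. They preserve the $3$-forms up to sign. A subsequence converges to some $f\in\Gamma$, and for large $j$ they are homotopic to $f$ on $X_0$ and on the links. For every small $p\in\overline{\cP^\circ}$ the period of $M(p)$ is $p$, by continuity. So $p_j'=f\cdot p_j$ for large $j$.

Thus the induced map is continuous and injective on a compact neighbourhood of $0$ in $\overline{\cP^\circ}/\Gamma$. It is therefore a homeomorphism onto its image.
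\end{proof}

\section{Applications and open problems}\label{appsec}

\subsection{Which conifolds can be smoothed}

In~\cite{K} a cohomological condition is needed for a particular gluing construction to work. Theorem~\ref{mainthm} shows that no other smoothing can avoid it. The degree $4$ part of the condition can always be met.

\begin{cor}\label{smoothcor}
Let $X$ be as in Theorem~\ref{mainthm}. Then $X$ is a Gromov--Hausdorff limit of smooth compact $\G$~manifolds if and only if some class in $H^3(X^\circ)$ restricts to a nonzero element of $\cB(\Sigma_i)$ on every link $\Sigma_i=\SSS$. In particular, this always holds if every link is $\CP$.
\end{cor}
\begin{proof}
The conditions on $p_3$ and $p_4$ are independent, so we need only find $p_4$. Let $e$ be a nonzero element of $\cB(\CP)$. The first Pontryagin class of $\CP$ is nonzero, so $e=\lambda\,p_1(\CP)$ for some $\lambda\neq0$. The restriction of $TX^\circ$ to $\Sigma_i$ is $T\Sigma_i\oplus\R$. Hence $\lambda\,p_1(X^\circ)$ restricts to $e$ on every link $\CP$.
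\end{proof}

The restriction of $p_1$ to the links also appears in Witten's study of anomaly cancellation~\cite{Wi}. Note that if $m$ of the links are $\SSS$, then the $\G$~manifolds near $X$ fall into at most $3^m$ diffeomorphism types, one for each choice of rays.

\subsection{The boundary of the moduli space}

\begin{cor}
Suppose $X$ has one singular point. If the link is $\CP$, then $X\in\overline\cM$. If it is $\SSS$, then $X\in\overline\cM$ exactly when the line $\im\Upsilon^3$ contains a ray of $\cB(\Sigma)$. Whenever $X\in\overline\cM$, a neighbourhood of $X$ is homeomorphic to a neighbourhood of $0$ in
\[
\big(\ker\Upsilon^3\times[0,\infty)\big)/\Gamma .
\]
Its boundary consists of CS manifolds, and its interior of smooth manifolds of a single diffeomorphism type.
\end{cor}
\begin{proof}
For $\CP$ we have $\Upsilon^3=0$, and $\Upsilon^4$ is surjective by the proof of Corollary~\ref{smoothcor}. For $\SSS$, the image of $\Upsilon^3$ is a line by Poincar\'e--Lefschetz duality, and a line contains at most one of the three rays. In both cases $\overline{\cP^\circ}$ is empty or is a half-space bounded by $\ker\Upsilon^3$.
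\end{proof}

The space $\ker\Upsilon^3$ is the image of $H^3_{\mathrm{cs}}(X^\circ)$ in $H^3(X^\circ)$. Its dimension is that of the reduced CS moduli space in~\cite[\S6.4]{KL}. The corollary also shows that the transition between the three branches of~\cite{AW} cannot take place in a compact $\G$~manifold through a space with only one singular point.

\subsection{Vanishing cycles}

\begin{cor}
In Theorem~\ref{canonthm}, if $\delta$ is small, then $B(q,\frac12)$ contains a calibrated sphere of diameter comparable to $t(v)$. It is a coassociative $S^4$ for $\CP$ and an associative $S^3$ for $\SSS$.
\end{cor}
\begin{proof}
After rescaling by $t(v)^{-1}$, the form $F^*\ph$ is a small closed perturbation of the Bryant--Salamon form near the zero section, which is calibrated. We apply McLean's deformation theory~\cite{Mc} and the implicit function theorem. The coassociative $S^4$ persists because $H^3(S^4)=0$. The associative $S^3$ persists because its deformation operator is the Dirac operator of the round sphere, which is invertible.
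\end{proof}

\subsection{Open problems}\label{opensec}

\begin{itemize}
\item The link $\mathrm{SU}(3)/T^2$ has infinitesimal nearly K\"ahler deformations, so Proposition~\ref{specprop}(a) fails at the eigenvalue $12$. This is not only a defect of the method, since Chen~\cite{Ch} constructed local $\G$~metrics converging to this cone at a logarithmic rate. What replaces Theorem~\ref{canonthm} in this case?
\item For free quotients of $\SSS$, the possible bubbles include orbifolds and the AC manifolds of~\cite{FHN1}. A classification of the invariant solutions, including the incomplete ones, would be the first step towards extending Theorem~\ref{mainthm}.
\item Which subspaces $\im\Upsilon^3$ occur for compact CS $\G$~manifolds? In particular, is there one that fails the condition of Corollary~\ref{smoothcor}, and so is not a limit of smooth $\G$~manifolds?
\end{itemize}

\end{document}
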